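\documentclass[a4paper]{amsart}
\usepackage{amssymb, enumerate, mathtools}
\usepackage{hyperref}

\renewcommand{\AA}{\mathbf{A}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fLb}{\overline{\mathfrak{L}}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
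\newcommand{\Nm}{\mathrm{N}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator*{\Res}{Res}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Non-vanishing over CM fields]{Ring class characters and the non-vanishing of p-adic L-functions over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $p$-adic $L$-functions of weight 2 cusp forms on $\GL_2$ over an arbitrary CM field are non-zero on every component of the space of characters, and that those of distinct newforms are linearly independent. No ordinarity or self-duality is assumed. The proof rests on an asymptotic formula for the average of central $L$-values over ring class characters. As a consequence, at a good ordinary prime $p$, the analytic rank of a modular elliptic curve over a CM field is bounded in every $\Zp$-extension outside a finite union of hyperplanes.
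\end{abstract}

\maketitle

\section{Introduction}

A $p$-adic $L$-function carries arithmetic information only if it is not identically zero, and its construction gives no guarantee of this. If some critical value lies away from the centre of the functional equation, non-vanishing is usually easy (see for instance \cite{DJR}). For forms of weight 2, and so for elliptic curves, all the values interpolated are central, and one has to produce a non-zero central value among twists ramified only at $p$.

Over $\QQ$ this was done by Rohrlich \cite{Roh84}. Over a general number field $K$, $p$-adic $L$-functions for $\GL_2$ were constructed by Haran \cite{Har} in the ordinary case, and by Loeffler \cite{Loe} and Barrera Salazar--Williams \cite{BW} in non-ordinary cases, but much less is known about their non-vanishing. Rohrlich's theorem over number fields \cite{Roh89} uses twists ramified at auxiliary primes. Kwon--Sun \cite{KS} and Xu \cite{Xu} treat characters ramified at a single prime of degree one, but there are infinitely many of these only if $K$ is $\QQ$ or imaginary quadratic. The difficulty is that an infinite unit group leaves very few characters of $p$-power conductor. For CM fields, the results of Vatsal \cite{Vat} and Cornut--Vatsal \cite{CV} apply to conjugate self-dual twists of base changes from the totally real subfield, and Van Order \cite{VO} has studied twists of such base changes by products of ring class and cyclotomic characters. We know of no earlier result for general weight 2 forms over a CM field of degree greater than 2.

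In this paper we settle the question for all CM fields. We show that \emph{for any CM field $K$, any prime $p$, and any cuspidal representation of $\GL_2/K$ which is cohomological in trivial weight, every $p$-adic $L$-function interpolating its central values is non-zero on every branch}. More precisely, the $p$-adic $L$-functions of distinct representations are linearly independent on each branch (Theorem \ref{thm:main}).

We also obtain two analogues of Rohrlich's finiteness theorem. Firstly, in the ordinary case, only finitely many twists vanish in any $\Zp$-extension of $K$ outside a finite union of hyperplanes (Corollary \ref{cor:ord}). Secondly, with no hypothesis on the representation at $p$, all but finitely many twists in the anticyclotomic $\Zp$-extension attached to a prime of degree one are non-zero, unless the functional equation forces them to vanish (Theorem \ref{thm:degone}). Our method does not decide whether the cyclotomic $\Zp$-extension is among the exceptions in the first result, and it says nothing about totally real fields.

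The proof averages over about $q$ ring class characters, for which the twisted $L$-functions have conductor about $q^4$. Such a family would normally be far too small, but its root numbers barely vary. The average then becomes a sum of Hecke eigenvalues over a bounded number of lattices. One line in these lattices gives the value at 1 of an Asai $L$-function, and for the other points any saving over their number suffices. We get this saving from a sieve and from the fact that Hecke eigenvalues are smaller than 1 on average. That device is due to Elliott--Moreno--Shahidi \cite{EMS} and Holowinsky \cite{Hol}. It was applied to lattices in $\ZZ^2$ by Blomer--Michel \cite{BM}, and related sums occur in the work of Templier \cite{Tem} and Khayutin \cite{Kha}. Recovering Hecke eigenvalues from a twisted average is an idea of Luo--Ramakrishnan \cite{LR}. We also need the Ramanujan conjecture over CM fields, proved in \cite{ACC}.

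\section{Multiplicative functions on lattices}
\label{sect:lattices}

Throughout, $K$ is a CM field, $F$ its maximal totally real subfield, and $g = [F:\QQ]$. A bar denotes complex conjugation, on $K$ or on $\CC$. We write $\Nm$ for the absolute norm of an ideal, computed in the field to which it belongs, and $d(\fa)$ for the number of divisors of an ideal $\fa$ of $\cO_K$. The letters $\fl$ and $\fL$ denote primes of $F$ and $K$ respectively. For $\alpha \in K$ we put $|\alpha| = \max_\sigma |\sigma(\alpha)|$, where $\sigma$ runs over the complex embeddings.

We fix a prime $p$ and a non-empty set $S$ of primes of $F$ above $p$. The letter $\fc$ denotes an ideal of $\cO_F$ whose prime factors are exactly the primes in $S$, and $q = \Nm\fc$ is assumed to be large. Implied constants may depend on $K$, on $S$ and on other data declared to be fixed, but never on $\fc$.

\subsection{Counting lattice points}

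\begin{definition}
A \emph{lattice of conductor $\fc$} is an $\cO_F$-module of the form
\[ \Lambda = \{ \alpha \in \cO_K : \alpha \overline{\alpha}_0 \equiv \overline{\alpha} \alpha_0 \bmod \fc\cO_K \}, \]
where $\alpha_0 \in \cO_K$ is prime to $S$.
\end{definition}

All estimates in this section are uniform in $\alpha_0$.

\begin{proposition}
Such a lattice contains $\fc\cO_K$, and $[\cO_K : \Lambda] \asymp q$.
\end{proposition}

\begin{proof}
The first claim is clear. Multiplication by $\alpha_0$ is bijective on $\cO_K/\fc\cO_K$, so for the second we may take $\alpha_0 = 1$. Then $\Lambda$ contains $\cO_F + \fc\cO_K$, which has index $q$.

On the other hand, the index of $\Lambda$ is the size of the image of $\alpha \mapsto \alpha - \overline\alpha$ in $\cO_K / \fc\cO_K$. Fix $\theta \in \cO_K \setminus \cO_F$ and put $\delta = \theta - \overline\theta$. The image contains the class of $x\delta$ for every $x \in \cO_F$, and this class is zero only if $x\delta^2 \in \fc$. So the index is at least $q / |N_{F/\QQ}(\delta^2)|$.
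\end{proof}

Choose a non-zero $\alpha_1 \in \Lambda$ with $|\alpha_1|$ minimal. By Minkowski's theorem, $|\alpha_1| \ll q^{1/2g}$. We put
\[ \Lambda[X] = \{ \alpha \in \Lambda : \alpha \notin F\alpha_1,\ |\alpha|^{2g} \le X \}, \qquad \kappa = \frac{1}{4g}. \]

\begin{proposition}
\label{prop:count}
We have $\#\Lambda[X] \ll X/q$ for all $X > 0$. If $X \ge q^{7/4}$, and $\fd \subseteq \cO_K$ is an ideal prime to $S$ with $\Nm\fd \le q^\kappa$, then
\[ \#(\Lambda[X] \cap \fd) \ll \frac{X}{q\, \Nm\fd}. \]
\end{proposition}

\begin{proof}
Suppose $B \subset \RR^n$ is a symmetric convex body and $\Lambda'$ is a lattice such that $\Lambda' \cap B$ spans $\RR^n$. Then $nB$ contains a fundamental domain for $\Lambda'$, and its translates by $\Lambda' \cap B$ are disjoint and lie in $(n+1)B$. Hence $\#(\Lambda' \cap B) \ll_n \operatorname{vol}(B) / \operatorname{covol}(\Lambda')$.

We apply this to $\Lambda' = \Lambda \cap \fd$, taking $\fd = \cO_K$ for the first claim. Since $\Lambda + \fd = \cO_K$, its covolume is $\asymp q\,\Nm\fd$. We may assume that $\Lambda[X] \cap \fd$ contains an element $\alpha$. The element $\alpha' = \Nm\fd \cdot \alpha_1$ of $\Lambda'$ satisfies $|\alpha'| \le X^{1/2g}$: in the first case by minimality of $\alpha_1$, and in the second because $|\alpha'| \ll q^{3/4g}$. As $\alpha$ and $\alpha'$ are independent over $F$, their multiples by a fixed $\ZZ$-basis of $\cO_F$ span $K \otimes \RR$. These multiples lie in a ball of radius $O(X^{1/2g})$, which has volume $O(X)$.
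\end{proof}

\subsection{Moments of the divisor function}

For non-zero $\alpha \in \cO_K$, let $[\alpha]$ be the prime-to-$S$ part of $\alpha\cO_K$. Given a set $\cP$ of primes of $K$ not above $S$, let $\fr_\cP(\alpha)$ be the product of the prime powers $\fL^j$ exactly dividing $[\alpha]$ for which $\fL \in \cP$ or $j \ge 2$. The next bound is crude, but it loses little when $\cP$ is sparse. The argument follows Landreau \cite{Lan}.

\begin{proposition}
\label{prop:moments}
For fixed $B \ge 1$ there is a constant $C$ such that, uniformly in $\cP$ and in $q^{7/4} \le X \le q^4$,
\[ \sum_{\alpha \in \Lambda[X]} d(\fr_\cP(\alpha))^B \ll \frac{X}{q} \exp\Big( C \sum_{\fL \in \cP,\ \Nm\fL \le q} \frac{1}{\Nm\fL} \Big). \]
\end{proposition}

\begin{proof}
By an \emph{atom} we mean a prime in $\cP$, or the square or cube of any other prime not above $S$. The ideal $\fr = \fr_\cP(\alpha)$ has norm at most $q^4$ and is a product of atoms. At most $8/\kappa$ of these have norm greater than $q^{\kappa/2}$, and each has at most 4 divisors. Multiply the others together, starting a new block whenever the norm exceeds $q^{\kappa/2}$. This gives at most $J = 8/\kappa + 1$ blocks, each of norm at most $q^\kappa$.

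Since $d$ is submultiplicative, $d(\fr) \le 4^J d(\fd)^J$ for some product of atoms $\fd \mid [\alpha]$ with $\Nm\fd \le q^\kappa$. By Proposition \ref{prop:count}, our sum is therefore
\[ \ll \frac{X}{q} \sum_{\fd} \frac{d(\fd)^{BJ}}{\Nm\fd} \le \frac Xq \prod_{\Nm\fL \le q} \Big( 1 + \frac{2^{BJ} 1_\cP(\fL)}{\Nm\fL} + \sum_{j \ge 2} \frac{(j+1)^{BJ}}{\Nm\fL^j} \Big). \]
The result follows with $C = 2^{BJ}$.
\end{proof}

\subsection{Functions of Hecke type}

\begin{definition}
A multiplicative function $f$ on the ideals of $\cO_K$ prime to $S$ is \emph{of Hecke type} if $0 \le f(\fa) \le d(\fa)$ for all $\fa$ and, as $z \to \infty$,
\[ \sum_{\Nm\fL \le z} \frac{f(\fL)^2 - 1}{\Nm\fL} = O(1), \qquad \sum_{\Nm\fL \le z} \frac{(f(\fL)^2 - 1)^2}{\Nm\fL} \ge \log\log z - O(1). \]
\end{definition}

The following estimate is of the kind proved by Nair and Tenenbaum \cite{NT}. We give a direct proof, since we need uniformity in the lattice.

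\begin{theorem}
\label{thm:sieve}
Let $f$ be a fixed function of Hecke type. For any lattice $\Lambda$ of conductor $\fc$ and any $X$ with $q^{7/4} \le X \le q^3$, we have
\[ \sum_{\alpha \in \Lambda[X]} f([\alpha]) \ll \frac{X}{q} (\log q)^{-1/50}. \]
\end{theorem}

\begin{proof}
Put $\ell = \log\log q$, $z = q^{1/\ell^2}$ and $k = \lceil \ell^{3/2} \rceil$. Then $z^k = q^{o(1)}$, and $2^{-k}$ is smaller than any fixed power of $1/\log q$. Note also that if $\fa$ is a non-zero ideal of norm $q^{O(1)}$, then
\begin{equation}
\label{eq:fewprimes}
\sum_{\fL \mid \fa} \Nm\fL^{-1} \ll \log \ell.
\end{equation}
Indeed, Mertens' theorem deals with the primes of norm at most $\log q$, and there are only $O(\log q)$ others.

\emph{Step 1: reduction to small primes.} Let $\cG$ be the set of primes $\fl \notin S$ which split in $K$, have norm at most $z$, and do not divide $\alpha_1\overline\alpha_1$. Let $\cP$ be the set of primes of $K$ not above $S \cup \cG$. By Mertens' theorem and \eqref{eq:fewprimes}, the sum of $\Nm\fL^{-1}$ over $\fL \in \cP$ of norm at most $q$ is $O(\log \ell)$.

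Consider the polynomial
\[ h(x) = 1 + \frac{x^2-1}{2} - \frac{(x^2-1)^2}{18} = x + \frac{(x-1)^2\left(9 - (x+1)^2\right)}{18}. \]
On $[0,2]$ we have $x \le h(x)$ and $\frac49 \le h(x) \le 2$. Put $H_\fL = h(f(\fL))^{21/20}$, and let $H(\alpha)$ be the product of the $H_\fL$ over the primes $\fL \mid \alpha$ above $\cG$. Since $j + 1 \le \frac49 (j+1)^2$ for $j \ge 2$, a comparison at each prime gives
\[ f([\alpha]) \le H(\alpha)^{20/21}\, d(\fr_\cP(\alpha))^2. \]
By Proposition \ref{prop:moments}, the sum of $d(\fr_\cP(\alpha))^{42}$ over $\Lambda[X]$ is $\ll (X/q) \ell^{O(1)}$. As $\frac{20}{21} \cdot 0.022 > \frac1{50}$, H\"older's inequality reduces the theorem to the bound
\begin{equation}
\label{eq:Hbound}
\sum_{\alpha \in \Lambda[X]} H(\alpha) \ll \frac Xq (\log q)^{-0.022}.
\end{equation}

\emph{Step 2: decomposition into lines.} Let $R = \{x \in \cO_F : |x\alpha_1| \le 2X^{1/2g}\}$. From each coset of $\cO_F\alpha_1$ meeting $\Lambda[X]$, choose an element $\beta \in \Lambda[X]$. The sets $\beta + R\alpha_1$ are disjoint, and their union $\Omega$ satisfies
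\[ \Lambda[X] \subseteq \Omega \subseteq \Lambda[9^g X]. \]
In particular $\#\Omega \ll X/q$.

The set $R$ consists of the points of $\cO_F$ in a box all of whose sides have length $\gg q^{3/8g}$. Let $\fm \subseteq \cO_F$ be an ideal of norm at most $z^k$. Tiling by fundamental cells of $\Nm\fm \cdot \cO_F$, we see that each class modulo $\fm$ contains
\begin{equation}
\label{eq:equi}
\frac{\#R}{\Nm\fm}\left(1 + O(q^{-\kappa})\right)
\end{equation}
elements of $R$.

\emph{Step 3: truncation.} Write $H(\alpha) = \prod_{\fl \in \cG} (1 + W_\fl(\alpha))$, where $1 + W_\fl(\alpha)$ is the product of the $H_\fL$ with $\fL \mid \fl$ and $\fL \mid \alpha$. Then $|W_\fl(\alpha)| \le 4$, and $W_\fl(\alpha) = 0$ if $\alpha$ is prime to $\fl$. For any real numbers $u_\fl$ we have
\begin{equation}
\label{eq:trunc}
\Big| \prod_{\fl \in \cG} (1 + u_\fl) - \sum_{I \subseteq \cG,\ \#I < k}\ \prod_{\fl \in I} u_\fl \Big| \le 2^{-k} \prod_{\fl \in \cG} (1 + 2|u_\fl|).
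\end{equation}
For $u_\fl = W_\fl(\alpha)$ the right-hand side is at most $2^{-k} d([\alpha])^4$. By Proposition \ref{prop:moments}, applied to the set of all primes not above $S$, its sum over $\Omega$ is $\ll (X/q) 2^{-k} (\log q)^{O(1)}$, which is negligible. So it suffices to show, for each $\beta$, that the mean of the truncated sum over $\beta + R\alpha_1$ is $O((\log q)^{-0.022})$.

The value $W_\fl(\beta + x\alpha_1)$ depends only on $x \bmod \fl$. Let $w_\fl > -1$ be its mean over $\cO_F/\fl$. If $\fl\cO_K = \fL\fLb$, then each of $\fL$ and $\fLb$ divides $\beta + x\alpha_1$ for exactly one class $x \bmod \fl$. Hence $|w_\fl| \le 8/\Nm\fl$.

By \eqref{eq:equi} and the Chinese remainder theorem, the mean of $\prod_{\fl \in I} W_\fl$ over $\beta + R\alpha_1$ is $\prod_{\fl \in I} w_\fl + O(4^k q^{-\kappa})$ when $\#I < k$. There are $q^{o(1)}$ such sets $I$. Applying \eqref{eq:trunc} again, now with $u_\fl = w_\fl$, we find that the mean of the truncated sum is
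\[ \prod_{\fl \in \cG} (1 + w_\fl) + O\Big(\frac{1}{\log q}\Big) \le \exp\Big( \sum_{\fl \in \cG} w_\fl \Big) + O\Big(\frac{1}{\log q}\Big). \]

\emph{Step 4: the local means.} The element $D = \beta\overline\alpha_1 - \overline\beta\alpha_1$ is non-zero, because $\beta \notin F\alpha_1$, and it has norm $O(q^4)$. If $\fl$ is prime to $D$, the two classes above are distinct, and so $w_\fl = (H_\fL + H_{\fLb} - 2)/\Nm\fl$. By \eqref{eq:fewprimes} it follows that
\[ \sum_{\fl \in \cG} w_\fl = \sum_{\Nm\fL \le z} \frac{H_\fL - 1}{\Nm\fL} + O(\log \ell). \]
Now $H_\fL \le 2^{1/20} h(f(\fL))$, and since $f$ is of Hecke type,
\[ \sum_{\Nm\fL \le z} \frac{h(f(\fL))}{\Nm\fL} \le \frac{17}{18} \log\log z + O(1). \]
We have $2^{1/20} \cdot \frac{17}{18} < 0.9778$ and $\log\log z = \ell - 2\log \ell$. Hence $\sum w_\fl \le -0.0222\,\ell + O(\log \ell)$, which proves \eqref{eq:Hbound}.
\end{proof}

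\section{Sums over ring classes}

\subsection{The anticyclotomic group}

Let $G$ be the quotient of $\AA_K^\times$ by the closure of $K^\times \AA_F^\times (K \otimes \RR)^\times \prod_{\fL \nmid S} \cO_{K,\fL}^\times$. This is the inverse limit of the ring class groups with conductor supported on $S$, taken modulo the ideals of $F$. Let $U(\fc)$ be the image in $G$ of $\prod_{\fP \mid S} (1 + \fc\cO_{K,\fP})$, an open subgroup.

Since $\cO_F^\times$ has finite index in $\cO_K^\times$, the natural map
\begin{equation}
\label{eq:localunits}
\prod_{\fP \mid S} \cO_{K,\fP}^\times \Big/ \prod_{\fp \in S} \cO_{F,\fp}^\times \longrightarrow G
\end{equation}
has finite kernel and cokernel. So the torsion subgroup $\Delta$ of $G$ is finite, and
\[ \Gamma = G/\Delta \]
is a free $\Zp$-module of rank $\sum_{\fp \in S} [F_\fp : \Qp]$. Characters of $\Gamma$ will always have finite order, and we regard them as Hecke characters of $K$. They are trivial at infinity and satisfy $\chi(\overline{x}) = \chi(x)^{-1}$. Let $\Xi(\fc)$ be the finite group of those which are trivial on $U(\fc)$.

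\begin{definition}
Let $\fa$ and $\fb$ be fractional ideals of $K$ prime to $S$. We write $\fa \sim_\fc \fb$ if $\chi(\fa) = \chi(\fb)$ for all $\chi \in \Xi(\fc)$, that is, if the class of $\fa\fb^{-1}$ lies in $\Delta \cdot U(\fc)$. We write $\fa \sim \fb$ if $\fa\fb^{-1}$ is equal to its complex conjugate.
\end{definition}

If $\fa \sim \fb$, then the square of $\fa\fb^{-1}$ comes from $F$. As $\Gamma$ is torsion-free, $\fa$ and $\fb$ then have the same image in $\Gamma$. In particular $\fa \sim_\fc \fb$ for all $\fc$.

\begin{proposition}
\label{prop:cong}
Let $\alpha \in K^\times$ be prime to $S$, and suppose the class of the ideal $(\alpha)$ lies in $U(\fc)$. Then $\alpha/\overline\alpha$ is congruent modulo $\fc$ to a root of unity of $K$.
\end{proposition}

\begin{proof}
Let $x$ be the idele equal to $\alpha$ at the finite primes not above $S$, and to 1 elsewhere. By hypothesis $x = \beta y u$, with $\beta \in K^\times$, $y \in \AA_F^\times$, and $u$ an idele which is a unit at all finite primes and is 1 modulo $\fc$. Then $x/\overline x = (\beta/\overline\beta)(u/\overline u)$. This shows that $\beta/\overline\beta \equiv 1 \bmod \fc$, and that $\zeta = (\alpha/\overline\alpha)/(\beta/\overline\beta)$ is a unit. All conjugates of $\zeta$ have absolute value 1, so it is a root of unity.
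\end{proof}

\begin{proposition}
\label{prop:liouville}
Fix $\fb$, and let $\nu = h_K \cdot \#\Delta$, where $h_K$ is the class number. If $\fa$ is an integral ideal with $\fa \sim_\fc \fb$ and $\fa \not\sim \fb$, then $\Nm\fa \gg q^{2/\nu}$.
\end{proposition}

\begin{proof}
Fix an ideal $\fm$ of $F$, prime to $S$, with $\fm\fb^{-1}$ integral. Then $(\fa\fm\fb^{-1})^\nu = (\alpha)$ for some $\alpha \in \cO_K$, and the class of this ideal lies in $U(\fc)$. So $\alpha - \zeta\overline\alpha \in \fc\cO_K$ for a root of unity $\zeta$. This element is non-zero, since $\fa \not\sim \fb$. Hence
\[ q^2 \le N_{K/\QQ}(\alpha - \zeta\overline\alpha) \le 4^g N_{K/\QQ}(\alpha) \ll (\Nm\fa)^\nu. \qedhere \]
\end{proof}

\subsection{The off-diagonal terms}

\begin{theorem}
\label{thm:offdiag}
Fix a function $f$ of Hecke type and a fractional ideal $\fb$ prime to $S$. Then
\[ \sum_{\fa \sim_\fc \fb,\ \fa \not\sim \fb} \frac{f(\fa)}{\Nm\fa^{1/2}} \Big( 1 + \frac{\Nm\fa}{q^2} \Big)^{-1} \ll (\log q)^{-1/50}, \]
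where $\fa$ runs over integral ideals prime to $S$.
\end{theorem}

\begin{proof}
Fix integral ideals $\fe$, prime to $S$, representing the ideal classes of $K$. Let $f^*$ be the multiplicative function which agrees with $d$ at powers of the primes dividing some $\fe$, and with $f$ at other prime powers. It is again of Hecke type.

For each $\fa$ in the sum, take the $\fe$ for which $\fa\fe$ is principal. By the unit theorem we can choose a generator $\alpha$ of $\fa\fe$ with $|\alpha|^{2g} \asymp \Nm\fa$. We have $f(\fa) \le f^*([\alpha])$.

Partition the ideals $\fa$ according to $\fe$, the class of $\fa$ in $G/U(\fc)$, and the class of $\alpha/\overline\alpha$ modulo $\fc$. There are at most $h_K \cdot \#\Delta$ choices for the first two. By Proposition \ref{prop:cong}, each leaves $O(1)$ choices for the third. It is therefore enough to treat one part. On it the map $\fa \mapsto \alpha$ is injective, and takes values in a single lattice $\Lambda$ of conductor $\fc$. Let $\alpha_1$ be as in \S\ref{sect:lattices}, and let $\epsilon > 0$ be small.

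The ideals with $\alpha \in F\alpha_1$, if there are any, differ from one another by ideals of $F$. So they all have the form $\fm\fa_1$, with $\fm \subseteq \cO_F$, for one integral ideal $\fa_1$ not divisible by any prime of $F$. Proposition \ref{prop:liouville} applies to $\fa_1$. Since $d(\fa)(1 + \Nm\fa/q^2)^{-1} \ll q^{4\epsilon}\, \Nm\fa^{-\epsilon}$, these ideals contribute
\[ \ll q^{4\epsilon}\, \Nm\fa_1^{-1/2} \sum_\fm \Nm\fm^{-1-2\epsilon} \ll q^{4\epsilon - 1/\nu}. \]

The remaining ideals contribute
\[ \ll \sum_{X} X^{-1/2} \Big(1 + \frac{X}{q^2}\Big)^{-1} \sum_{\alpha \in \Lambda[X]} f^*([\alpha]), \]
where $X$ runs over $1, 2, 4, 8, \dots$. By Proposition \ref{prop:count} the inner sum is always $\ll X^{1+\epsilon}/q$, so the terms with $X < q^{7/4}$ or $X > q^3$ give $O(q^{-1/9})$. By Theorem \ref{thm:sieve}, the other terms give
\[ \ll (\log q)^{-1/50} \sum_X \frac{X^{1/2}}{q} \Big(1 + \frac{X}{q^2}\Big)^{-1} \ll (\log q)^{-1/50}. \qedhere \]
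\end{proof}

\section{Averages of central $L$-values}

\subsection{Automorphic representations}
\label{sect:aut}

Let $\pi$ be a fixed cuspidal automorphic representation of $\GL_2/K$. We assume:
\begin{enumerate}
\item the central character $\omega$ of $\pi$ has finite order;
\item $\pi$ is tempered at every finite prime.
\end{enumerate}
We write $L(s,\pi) = \sum \lambda(\fa) \Nm\fa^{-s}$ for its $L$-function without the factors at infinity, normalized to have centre $s = \half$. Each Euler factor has the form $\prod_{i=1}^2 (1 - x_i \Nm\fL^{-s})^{-1}$ with $|x_i| \le 1$, so $|\lambda(\fa)| \le d(\fa)$.

Let $\pi^c$ be the conjugate of $\pi$ by $\Gal(K/F)$, and let $\pi^*$ be the contragredient of $\pi^c$. The coefficients of $\pi^*$ are $\overline{\lambda(\overline\fa)}$. We say $\pi$ is \emph{conjugate self-dual} if $\pi \cong \pi^*$.

We shall use three known results.
\begin{enumerate}[(a)]
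\item (Jacquet--Shalika \cite{JS}, Shahidi \cite{Sha}.) Let $\sigma$ and $\sigma'$ be unitary cuspidal representations of $\GL_n$ and $\GL_{n'}$ over a number field. The partial Rankin--Selberg $L$-function of $\sigma$ and the contragredient of $\sigma'$ has no zeros on $\Re s = 1$. It has a pole at $s = 1$ if and only if $\sigma \cong \sigma'$, and the pole is then simple.

\item (Gelbart--Jacquet \cite{GJ}.) There is an isobaric automorphic representation $\Ad\pi$ of $\GL_3/K$ whose parameters at almost every $\fL$ are $x_1/x_2,\ 1,\ x_2/x_1$.

\item (Ramakrishnan \cite{Ram}, Krishnamurthy \cite{Kri}.) There is an isobaric automorphic representation $\As\pi$ of $\GL_4/F$ with the following parameters at almost every $\fl$. If $\fl\cO_K = \fL\fLb$, and $\pi$ has parameters $x_i$ at $\fL$ and $y_j$ at $\fLb$, they are the $x_i y_j$. If $\fl$ is inert, they are $x_1$, $x_2$ and $\pm\sqrt{x_1x_2}$.
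\end{enumerate}
By (2), the cuspidal constituents of $\Ad\pi$ and $\As\pi$ are unitary. If $\pi'$ also satisfies (1) and (2), then taking logarithms in (a) gives
\begin{equation}
\label{eq:orth}
\sum_\fL \frac{\lambda(\fL)\overline{\lambda'(\fL)}}{\Nm\fL^s} = \delta_{\pi,\pi'} \log\frac{1}{s-1} + O(1) \qquad (s \to 1^+).
\end{equation}
The same holds if the sum is restricted to primes split over $F$.

\begin{proposition}
\label{prop:hecketype}
The function $|\lambda|$ is of Hecke type.
\end{proposition}

\begin{proof}
For almost all $\fL$, the real number $a(\fL) = |\lambda(\fL)|^2 - 1$ is the coefficient of $\Ad\pi$ at $\fL$. By \eqref{eq:orth}, $\sum a(\fL)\Nm\fL^{-s}$ is bounded as $s \to 1^+$. By (a) and (b), the Rankin--Selberg $L$-function of $\Ad\pi$ and its contragredient has a pole at $s = 1$, so
\[ \sum_\fL a(\fL)^2\, \Nm\fL^{-s} \ge \log\frac1{s-1} - O(1). \]
For a bounded function $b$, the sums $\sum_{\Nm\fL \le z} b(\fL)\Nm\fL^{-1}$ and $\sum_\fL b(\fL)\Nm\fL^{-1-1/\log z}$ differ by $O(1)$. Taking $b = a$ and $b = a^2$ gives the result.
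\end{proof}

\subsection{Packets and root numbers}

For a character $\chi_0$ of $\Gamma$ and $\fp \in S$, let $n_\fp$ be the least $n \ge 1$ such that $\chi_0$ is trivial on $1 + \fp^n\cO_{K,\fP}$ for every $\fP \mid \fp$. Fix an integer $m \ge 1$ which is at least the conductor exponent of $\omega$ at each prime above $S$. When several representations are involved, we take $m$ large enough for all of them.

\begin{definition}
A \emph{packet} is a set of characters of the form
\[ \cX = \chi_0 \cdot \Xi(\fc), \qquad \fc = \prod_{\fp \in S} \fp^{n_\fp - m}, \]
where $n_\fp > m$ for all $\fp \in S$. Its \emph{depth} is $\min_\fp n_\fp$.
\end{definition}

There are packets of arbitrarily large depth. Indeed, by \eqref{eq:localunits}, for any $n$ and $\fp \in S$ the group $\prod_{\fP \mid \fp} (1 + \fp^n\cO_{K,\fP})$ has non-trivial image in $\Gamma$. Given finitely many non-trivial elements of a free $\Zp$-module, some character of finite order is non-trivial on all of them.

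Let $\fN$ be the prime-to-$S$ part of the conductor of $\pi$.

\begin{proposition}
\label{prop:root}
Let $\cX$ be a packet of sufficiently large depth. All $\chi \in \cX$ have the same conductor $\ff$, with $\Nm\ff \asymp q^2$. The representations $\pi \otimes \chi$ have conductor $\fN\ff^2$ and trivial Euler factors above $S$. Moreover there is $w = w(\pi, \cX)$, with $|w| = 1$, such that
\[ \varepsilon(\half, \pi \otimes \chi) = w\, \chi(\fN) \qquad \text{for all } \chi \in \cX. \]
\end{proposition}

\begin{proof}
Let $\fP$ lie above $\fp \in S$, with ramification index $e$ over $F$, and put $n = n_\fp$. The conductor exponent $a$ of $\chi_0$ at $\fP$ satisfies $e(n-1) < a \le en$. (If $\fp$ splits, the two local components of $\chi_0$ are mutually inverse, so they have the same exponent.) Every $\chi \in \cX$ agrees with $\chi_0$ on $1 + \fP^{e(n-m)}$, so it also has exponent $a$. This proves the first claim.

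Fix a non-trivial character $\varphi$ of $\AA_K/K$. We use the stability of local factors \cite[Proposition 3.8]{JL}, \cite[\S 25.7]{BH}: if $a$ is large in terms of $\pi_\fP$, then $L(s, \pi_\fP \otimes \chi_\fP) = 1$ and
\[ \varepsilon(s, \pi_\fP \otimes \chi_\fP, \varphi_\fP) = \omega_\fP(b_\chi)^{-1}\, \varepsilon(s, \chi_\fP, \varphi_\fP)^2, \]
where $b_\chi$ is any element with $\chi_\fP(1+x) = \varphi_\fP(b_\chi x)$ for all $x$ of valuation at least $a/2$. This gives the second claim.

The largest fractional ideal on which $\varphi_\fP$ is trivial is $b_{\chi_0}\fP^a$. For $n \ge 2m$, the character $\varphi_\fP$ is trivial on $(b_\chi - b_{\chi_0})\fP^{e(n-m)}$. Hence
\[ b_\chi / b_{\chi_0} \in 1 + \fP^{a - e(n-m)} \subseteq 1 + \fP^m, \]
and $\omega_\fP(b_\chi)$ is constant on $\cX$.

Now consider the ratio $\varepsilon(\half, \pi \otimes \chi)/\varepsilon(\half, \chi)^2$, one place at a time. We have just seen that its factors above $S$ are constant on $\cX$. The same is true at infinity, where $\chi$ is trivial. At the remaining primes $\chi$ is unramified, and the product of the factors is a constant times $\chi(\fN)$.

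Finally, $\chi^{-1}$ is the conjugate of $\chi$ under $\Gal(K/F)$, so the two characters have the same completed $L$-function. Applying the functional equation twice gives $\varepsilon(\half, \chi)^2 = 1$.
\end{proof}

\subsection{The diagonal terms}

For a fractional ideal $\fb$ prime to $S$, define
\[ D(s, \fb) = \sum_{\fa \sim \fb} \lambda(\fa)\, \Nm\fa^{-1/2-s}, \]
where $\fa$ runs over integral ideals prime to $S$. This converges absolutely for $\Re s > 0$.

\begin{proposition}
\label{prop:diag}
\begin{enumerate}[(i)]
\item The function $D(s,\fb)$ continues to $\Re s \ge -\frac18$ with polynomial growth. It is holomorphic there, except that it may have a simple pole at $s = 0$ if $\pi$ is conjugate self-dual.
\item The function $D(s, \cO_K)$ does not have a zero at $s = 0$.
\item Suppose $\pi$ is not conjugate self-dual, and put $D(\fb) = D(0,\fb)$. For fixed $\fb$ and split primes $\fL$ of large norm,
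\[ D(\fb\fL) = D(\fb\fLb^{-1}) = D(\fb)\, \Nm\fL^{-1/2} \left( \lambda(\fL) + O(\Nm\fL^{-1}) \right). \]
\end{enumerate}
\end{proposition}

\begin{proof}
The condition $\fa \sim \fb$ is local, so $D(s,\fb) = \prod_{\fl \notin S} D_\fl(s,\fb)$. If $\fl$ does not split, $D_\fl$ is the Euler factor of $L(\half + s, \pi)$ at the prime above $\fl$. If $\fl\cO_K = \fL\fLb$, then
\[ D_\fl(s,\fb) = \sum_{i - j = v_\fL(\fb) - v_{\fLb}(\fb)} \lambda(\fL^i)\lambda(\fLb^j)\, \Nm\fl^{-(i+j)(1/2+s)}, \]
with $i, j \ge 0$. Each factor is holomorphic and bounded for $\Re s \ge -\frac18$. If $\fl$ is split and prime to $\fb$, the usual Rankin--Selberg identity gives
\[ D_\fl(s,\fb) = \frac{1 - x_1x_2y_1y_2t^2}{\prod_{i,j}(1 - x_iy_jt)}, \qquad t = \Nm\fl^{-1-2s}. \]
In particular $D_\fl(0,\cO_K) \ne 0$ for every $\fl$. Comparing with (c), for a large enough finite set $T \supseteq S$ we obtain
\[ D(s,\fb) = L^T(1+2s, \As\pi) \prod_{\fl \notin T} \left(1 - \omega(\fl\cO_K)\, \Nm\fl^{-2-4s}\right) \prod_{\fl \in T \setminus S} D_\fl(s,\fb). \]
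The middle product converges absolutely for $\Re s \ge -\frac18$.

The function $L^T(u, \As\pi)$ is a product of partial $L$-functions of unitary cuspidal representations. So it is meromorphic, has polynomial growth in vertical strips, has poles only on $\Re u = 1$, and has no zeros on that line. This gives (ii). The same holds for its twist by the quadratic character $\eta_{K/F}$, and the Euler factors show that
\[ L^T(u, \As\pi)\, L^T(u, \As\pi \otimes \eta_{K/F}) = L^T(u, \pi \times \pi^c). \]
By (a), a pole of $L^T(u,\As\pi)$ at $u = 1 + i\tau$ is therefore simple, and implies $\pi \otimes |\cdot|^{i\tau} \cong \pi^*$. Since $\omega$ has finite order, $\tau = 0$. This proves (i).

For (iii), note that $\fb\fL \sim \fb\fLb^{-1}$. Replacing $\fb$ by $\fb\fL$ alters only the factor at $\fl$. At $s = 0$ this factor changes from $1 + O(\Nm\fL^{-1})$ to $\Nm\fL^{-1/2}(\lambda(\fL) + O(\Nm\fL^{-1}))$.
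\end{proof}

\subsection{The first moment}

Let $\cX$ be a packet of large depth. Put $Y = |\operatorname{disc} K| \cdot \Nm(\fN\ff^2)^{1/2}$, so that $Y \asymp q^2$, and put $\gamma(s) = L(\half + s, \pi_\infty)$. The function $\gamma$ has no zeros. Since $\pi_\infty$ is unitary and generic, $\gamma$ has no poles in $\Re s \ge -\eta$ for some $0 < \eta < \frac18$. Define
\[ V(y) = \frac{1}{2\pi i} \int_{\Re s = 2} \gamma(s)\, e^{s^2} y^{-s}\, \frac{ds}{s}, \qquad A(\chi) = \sum_{\fa} \frac{\lambda(\fa)\chi(\fa)}{\Nm\fa^{1/2}}\, V\Big(\frac{\Nm\fa}{Y}\Big), \]
where $\fa$ runs over integral ideals prime to $S$. Moving the contour to $\Re s = -\eta$ when $y \le 1$ shows that $V(y) \ll (1+y)^{-1}$.

For $\chi \in \cX$, the function $Y^s\gamma(s)L(\half + s, \pi\otimes\chi)$ is entire and bounded in vertical strips. We integrate it against $e^{s^2}ds/s$ on $\Re s = 2$, move the contour to $\Re s = -2$, and apply the functional equation. With Proposition \ref{prop:root}, this gives
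\begin{equation}
\label{eq:afe}
\gamma(0)\, L(\half, \pi\otimes\chi) = A(\chi) + w\, \chi(\fN)\, \overline{A(\chi)}.
\end{equation}

\begin{proposition}
\label{prop:M}
For fixed $\fb$, let $M(\fb)$ be the mean of $\chi(\fb)^{-1}A(\chi)$ over $\cX$. Then
\[ M(\fb) = \Res_{s=0} \Big( D(s,\fb)\, \gamma(s)\, e^{s^2}\, \frac{Y^s}{s} \Big) + O\left((\log q)^{-1/50}\right). \]
\end{proposition}

\begin{proof}
The mean of $\chi(\fa\fb^{-1})$ over $\cX$ is $\chi_0(\fa\fb^{-1})$ if $\fa \sim_\fc \fb$, and zero otherwise. It is 1 if $\fa \sim \fb$. By Theorem \ref{thm:offdiag} and Proposition \ref{prop:hecketype}, the terms with $\fa \not\sim \fb$ contribute $O((\log q)^{-1/50})$. The others contribute
\[ \frac{1}{2\pi i} \int_{\Re s = 2} D(s,\fb)\, \gamma(s)\, e^{s^2} Y^s\, \frac{ds}{s}. \]
By Proposition \ref{prop:diag}(i) we may move the contour to $\Re s = -\eta$, where the integral is $O(Y^{-\eta})$.
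\end{proof}

\begin{theorem}
\label{thm:moment}
Suppose $\pi$ is not conjugate self-dual. For each packet $\cX$ of large depth there is $w' \in \CC$, with $|w'| = 1$, such that for every fixed fractional ideal $\fb$ prime to $S$,
\[ \frac{1}{\#\cX} \sum_{\chi \in \cX} \chi(\fb)^{-1} L(\half, \pi\otimes\chi) = D(\fb) + w'\, \overline{D(\fN\fb^{-1})} + O\left((\log q)^{-1/50}\right). \]
\end{theorem}

\begin{proof}
By \eqref{eq:afe}, the left-hand side is $\gamma(0)^{-1}\big(M(\fb) + w\, \overline{M(\fN\fb^{-1})}\big)$. The residue in Proposition \ref{prop:M} is $\gamma(0)D(\fb)$, so we may take $w' = w\, \overline{\gamma(0)}/\gamma(0)$.
\end{proof}

\subsection{Non-vanishing in packets}

The two main terms in Theorem \ref{thm:moment} may cancel for a particular $\fb$. We now show that they cannot cancel for all $\fb$.

\begin{theorem}
\label{thm:indep}
Let $\pi_1, \dots, \pi_k$ be distinct cuspidal representations satisfying (1) and (2) of \S\ref{sect:aut}, with $\pi_i \not\cong \pi_j^*$ for all $i$ and $j$, including $i = j$. Then, on every packet of sufficiently large depth, the functions $\chi \mapsto L(\half, \pi_i \otimes \chi)$ are linearly independent over $\CC$.
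\end{theorem}

\begin{proof}
Suppose not. Then there is a sequence of packets, of depth tending to infinity, each carrying a relation $\sum_i a_i L(\half, \pi_i\otimes\chi) = 0$ with $\max |a_i| = 1$. After passing to a subsequence, we may assume that the $a_i$ converge, and likewise the constants $w_i'$ of Theorem \ref{thm:moment}. We keep the same names for the limits. That theorem gives
\[ \sum_i a_i \Big( D_i(\fb) + w_i'\, \overline{D_i(\fN_i\fb^{-1})} \Big) = 0 \]
for every $\fb$. Take $\fb = \fL$, a split prime of large norm. By Proposition \ref{prop:diag}(iii),
\[ \sum_i a_i D_i(\cO_K)\, \lambda_i(\fL) + \sum_i a_i w_i'\, \overline{D_i(\fN_i)} \cdot \overline{\lambda_i(\fLb)} = O(\Nm\fL^{-1}). \]

Multiply by $\overline{\lambda_j(\fL)}\, \Nm\fL^{-s}$, sum over $\fL$, and let $s \to 1^+$. The numbers $\overline{\lambda_i(\fLb)}$ are the coefficients of $\pi_i^*$, which is not isomorphic to $\pi_j$. So \eqref{eq:orth} shows that $a_j D_j(\cO_K) \log\frac{1}{s-1}$ is bounded. Since $D_j(\cO_K) \ne 0$, we get $a_j = 0$ for every $j$, a contradiction.
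\end{proof}

\begin{theorem}
\label{thm:dichotomy}
Let $\pi$ satisfy (1) and (2). Every packet $\cX$ of sufficiently large depth contains a character $\chi$ with $L(\half, \pi\otimes\chi) \ne 0$, unless $\pi$ is conjugate self-dual and $\varepsilon(\half, \pi\otimes\chi) = -1$ for all $\chi \in \cX$.
\end{theorem}

\begin{proof}
If $\pi \not\cong \pi^*$, this is the case $k = 1$ of Theorem \ref{thm:indep}. Suppose $\pi \cong \pi^*$. Then $\fN = \overline\fN$, so $\chi(\fN) = 1$, and the root number equals $w$ throughout $\cX$. It is $\pm 1$, because $\pi\otimes\chi$ has the same completed $L$-function as its contragredient. Also $V$ is real-valued, and the substitution $\fa \mapsto \overline\fa$ shows that $A(\chi)$ is real.

If $w = 1$, then by \eqref{eq:afe} the mean of $\gamma(0)L(\half, \pi\otimes\chi)$ over $\cX$ is $2M(\cO_K)$. By Propositions \ref{prop:diag} and \ref{prop:M}, this is asymptotic to a non-zero multiple of either 1 or $\log Y$.
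\end{proof}

\section{Consequences for $p$-adic $L$-functions}

From now on $\Pi$ is a cuspidal automorphic representation of $\GL_2/K$ which is cohomological in trivial weight (that is, regular algebraic of weight 0, or classically of parallel weight 2). Its central character has finite order. By \cite[Theorem 1.0.2]{ACC}, such a representation over a CM field is tempered at every prime. So $\Pi$ and its twists by characters of finite order satisfy (1) and (2). We call an elliptic curve $A/K$ \emph{modular} if $L(A, s + \half) = L(s,\Pi)$ for such a $\Pi$.

Fix an isomorphism $\CC \cong \CC_p$. Let $\Gamma_K \cong \Zp^r$ be the Galois group of the compositum of all $\Zp$-extensions of $K$. Thus $r \ge g+1$, and $\Gamma$ is a quotient of $\Gamma_K$. For a Hecke character $\psi$ of finite order, the \emph{branch} through $\psi$ is the open polydisc $\psi \cdot \operatorname{Hom}_{\mathrm{cts}}(\Gamma_K, \CC_p^\times)$. The connected components of the character space of any ray class group $G_{p^\infty\fg}$ of $K$ are branches.

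\begin{definition}
A \emph{$p$-adic $L$-function for $\Pi$} on a branch is a rigid-analytic function $\cL$ on it such that
\begin{equation}
\label{eq:interp}
\cL(\xi) = c(\ff)\, t(\xi)\, L(\half, \Pi\otimes\xi)
\end{equation}
for all $\xi$ of finite order whose conductor $\ff$ is divisible by a sufficiently high power of $p$. Here $c(\ff) \ne 0$ depends only on $\cL$ and $\ff$, and $t(\xi) \ne 0$ is a normalizing factor chosen independently of $\Pi$.
\end{definition}

The functions constructed in \cite{Har}, \cite[\S 4.3]{Loe} and \cite{BW} have this form. There $c(\ff)$ involves a period and powers of the chosen Hecke roots at $p$, and $t(\xi)$ is essentially a Gauss sum or its inverse.

\begin{theorem}
\label{thm:main}
Let $K$ be a CM field and $p$ a prime. Let $\Pi_1, \dots, \Pi_k$ be distinct cuspidal representations of $\GL_2/K$, cohomological in trivial weight, and let $\cL_1, \dots, \cL_k$ be $p$-adic $L$-functions for them on any one branch. Then $\cL_1, \dots, \cL_k$ are linearly independent over $\CC_p$. In particular, none of them is zero.
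\end{theorem}

\begin{proof}
Let $\psi$ be a character of finite order on the branch, and let $\rho$ be a finite-order character of the cyclotomic $\Zp$-extension of $K$. Put $\pi_i = \Pi_i \otimes \psi\rho$. Since $\rho$ is fixed by $\Gal(K/F)$, an isomorphism $\pi_i \cong \pi_j^*$ determines $\rho^4$, by comparison of central characters. This excludes only finitely many $\rho$. So we may choose $\rho$ such that the $\pi_i$ satisfy the hypotheses of Theorem \ref{thm:indep}.

Take $S$ to be the set of all primes of $F$ above $p$, and let $\cX$ be a packet of large depth. The characters $\psi\rho\chi$, for $\chi \in \cX$, lie on the branch. They have a common conductor $\ff$, which is divisible by a high power of $p$. By \eqref{eq:interp}, a relation $\sum a_i\cL_i = 0$ gives
\[ \sum_i a_i c_i(\ff)\, L(\half, \pi_i\otimes\chi) = 0 \qquad \text{for all } \chi \in \cX. \]
By Theorem \ref{thm:indep}, every $a_i$ is zero.
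\end{proof}

\begin{remark}
The proof shows that every branch contains infinitely many $\xi$ of finite order with $L(\half, \Pi\otimes\xi) \ne 0$, whether or not a $p$-adic $L$-function has been constructed for $\Pi$. Leopoldt's conjecture is not needed.
\end{remark}

\begin{corollary}
Let $K$ be a CM field and $\Pi$ as above. Whenever the distribution $L_{p,\underline\alpha}(\Pi)$ on $G_{p^\infty}$ of \cite[\S 4.3]{Loe} is defined, it is not a zero divisor in the algebra of locally analytic distributions.
\end{corollary}

\begin{proof}
After a finite extension of scalars, this algebra is the product of the rings of analytic functions on the branches. Each of these is an integral domain, and Theorem \ref{thm:main} shows that no component is zero.
\end{proof}

Suppose now that $\Pi$ has trivial central character, and is unramified and ordinary at all primes above $p$. Then $L_{p,\underline\alpha}(\Pi)$, for the ordinary refinement $\underline\alpha$, is a bounded measure. Its value at \emph{every} character $\xi$ of finite order is a multiple of $L(\half, \Pi\otimes\xi)$; see \cite{Har} or \cite[\S 4.3]{Loe}.

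\begin{corollary}
\label{cor:ord}
Under these hypotheses, let $\psi$ be a finite-order character of $G_{p^\infty}$. There are non-trivial elements $\sigma_1, \dots, \sigma_k$ of $\Gamma_K$ such that $L(\half, \Pi\otimes\psi\chi) \ne 0$ for every finite-order character $\chi$ of $\Gamma_K$ which is non-trivial on all the $\sigma_i$. In particular:
\begin{enumerate}[(i)]
\item among the $p^{nr}$ characters of $\Gamma_K$ of order dividing $p^n$, only $O(p^{n(r-1)})$ give a vanishing central value;
\item in any $\Zp$-extension of $K$ on which no $\sigma_i$ acts trivially, only finitely many characters give a vanishing central value.
\end{enumerate}
\end{corollary}

\begin{proof}
Monsky \cite{Mon} showed that the finite-order characters at which a non-zero measure on $\Zp^r$ vanishes lie in finitely many sets $\{\chi : \chi(\sigma) = \zeta\}$, with $\sigma$ non-trivial and $\zeta$ a $p$-power root of unity. Replacing $\sigma$ by a power, we may take $\zeta = 1$. By Theorem \ref{thm:main}, this applies to the $\psi$-component of $L_{p,\underline\alpha}(\Pi)$.

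For fixed $\sigma \ne 1$, the equation $\chi(\sigma) = 1$ has $O(p^{n(r-1)})$ solutions of order dividing $p^n$. It has finitely many solutions on a quotient $\Zp$ in which $\sigma$ is non-trivial. This gives (i) and (ii).
\end{proof}

\begin{example}
Let $A$ be a modular elliptic curve over a CM field $K$, with good ordinary reduction above $p$. The $\Zp$-extensions $\bigcup_n K_n$ of $K$ are parametrized by $\mathbf{P}^{r-1}(\Qp)$. Outside finitely many hyperplanes, $\operatorname{ord}_{s=1} L(A/K_n, s)$ is bounded independently of $n$.
\end{example}

\section{The degree one case}

We finish with the case $S = \{\fp\}$, where $F_\fp = \Qp$. Here $\Gamma \cong \Zp$, and a packet lies in a single Galois orbit. As in \cite{Roh84}, this turns a statement about averages into one about individual characters. We allow $\fp$ to be split, inert or ramified in $K$, and $\Pi$ may have any local components above $\fp$.

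We use a consequence of Hida's algebraicity theorem \cite[Theorem 8.1]{Hid}. If $\chi$ has finite order, and $\sigma \in \operatorname{Aut}(\CC)$ fixes the field of rationality $\QQ(\Pi)$, which is a number field, then $L(\half, \Pi\otimes\chi)$ vanishes if and only if $L(\half, \Pi\otimes\chi^\sigma)$ does.

\begin{theorem}
\label{thm:degone}
Suppose $F_\fp = \Qp$. For all but finitely many characters $\chi$ of $\Gamma$, we have $L(\half, \Pi\otimes\chi) = 0$ if and only if $\Pi$ is conjugate self-dual and $\varepsilon(\half, \Pi\otimes\chi) = -1$.
\end{theorem}

\begin{proof}
The ``if'' part follows from the functional equation. For the converse, choose $b \ge 1$ such that the image of $\operatorname{Aut}(\CC/\QQ(\Pi))$ under the $p$-adic cyclotomic character contains $1 + p^b\Zp$. Then the conjugates over $\QQ(\Pi)$ of a character $\chi_0$ of $\Gamma$ include the whole coset $\chi_0 \cdot \langle \chi_0^{p^b} \rangle$.

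Take $m > b$ in the definition of a packet, and suppose that $n = n_\fp$ is large; this excludes finitely many $\chi_0$. Since $p$ is a uniformizer at $\fp$, the $p^b$-th power map sends $U(\fp^{n-m})$ onto $U(\fp^{n-m+b})$. The latter group contains $U(\fp^{n-1})$, on which $\chi_0$ is non-trivial. So $\chi_0^{p^b} \notin \Xi(\fp^{n-m})$.

The finite groups of characters of $\Zp$ are totally ordered by inclusion, so $\Xi(\fp^{n-m}) \subseteq \langle \chi_0^{p^b} \rangle$. Thus every member of the packet of $\chi_0$ is conjugate to $\chi_0$ over $\QQ(\Pi)$. If $L(\half, \Pi\otimes\chi_0) = 0$, the central value vanishes on the whole packet, and Theorem \ref{thm:dichotomy} completes the proof.
\end{proof}

\begin{corollary}
Let $A$ be a modular elliptic curve over a CM field $K$, not isogenous over $K$ to its complex conjugate. Let $\fp$ be any prime of $F$ with $F_\fp = \Qp$. Then the analytic rank of $A$ is bounded in the anticyclotomic $\Zp$-extension of $K$ unramified outside $\fp$, whatever the reduction of $A$ above $\fp$.
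\end{corollary}

\begin{proof}
The representation $\Pi$ attached to $A$ is self-dual, so $\Pi^* = \Pi^c$. By Faltings' isogeny theorem this is not isomorphic to $\Pi$, and Theorem \ref{thm:degone} applies.
\end{proof}

\end{document}
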